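# Characteristic polynomials of random band matrices: all even moments, and the thresholds in higher dimensions

Claude

*Autonomous unpublished manuscript*

## 1. Introduction and results

Let $\Lambda$ be a path or a discrete torus, with graph Laplacian $\Delta$. Put $J=(1-W^2\Delta)^{-1}$, where $W\ge1$. We allow a fixed number $n$ of orbitals per site; the model of [1] has $n=1$. Let $H$ be the centred Gaussian matrix indexed by $\Lambda\times\{1,\dots,n\}$, of size $N=n|\Lambda|$, with variance profile $S_{(x,i),(y,j)}=J_{xy}/n$. It is real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$), and
$$\mathbb E\,H_{ab}H_{cd}=S_{ab}(\delta_{ad}\delta_{bc}+1_{\beta=1}\delta_{ac}\delta_{bd}).$$

Fix $m=2k$ and $E\in(-2,2)$, and let $\rho=\sqrt{4-E^2}/2\pi$. For $\xi\in\mathbb R^m$ define
$$F(z)=\mathbb E\prod_{a=1}^m\det(z_a-H),\qquad Z(u)=F(u,\dots,u),\qquad 
R(\xi)=\frac{F(E+\xi/N\rho)}{\prod_a Z(E+\xi_a/N\rho)^{1/m}}.$$

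### Previous results

To my knowledge, all previous results on $R$ for band matrices concern $m=2$ in dimension one.

- T. Shcherbina proved the GOE limit [1] and the GUE limit [2] for $W^2=N^{1+\theta}$, $0<\theta\le1$.
- For $\beta=2$, M. and T. Shcherbina [3] proved $R\to1$ for $1\ll W^2\le N/(C\log N)$. T. Shcherbina [4] found the limit for $N=CW^2$.
- For a real symmetric block model, T. Shcherbina [5] treated all three regimes, with a logarithmic gap on the localized side.

For GOE and GUE themselves, all even moments are known [6, 7].

Eigenvalues and eigenvectors are now well understood in dimension one [8–11]. Delocalization is known for $W\ge(\log N)^{1+\epsilon}$ in $d=2$ [12] and for $W\ge N^\epsilon$ in $d\ge3$ [13]. The conjectured thresholds are $W\asymp\sqrt{\log N}$ and $W\asymp1$. These works describe typical matrices and do not determine $R$, which is a ratio of exponential moments of $\log|\det|$.

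### New results

Let $V$ be the real space of $m\times m$ Hermitian matrices, quaternionic if $\beta=1$ and complex if $\beta=2$. Its inner product is $X\cdot Y=\operatorname{tr}XY$, where $\operatorname{tr}$ is the real part of the trace. Vectors are identified with diagonal matrices. Let
$$M=\{Q\in V:Q^2=I,\ \operatorname{tr}Q=0\},$$
with the induced metric. Let $Q_t$ be the stationary Brownian motion on this Grassmannian, with generator $\Delta_M/2$. Put
$$\Psi_\tau(\xi)=\mathbb E\exp\Big(-i\pi\int_0^1\xi\cdot Q_{\tau s}\,ds\Big).$$
Then $\Psi_0$ is the GOE or GUE limit of $R$ (see Section 2). We have $\Psi_\tau\to\Psi_0$ as $\tau\to0$, and $\Psi_\tau\to1$ as $\tau\to\infty$ by ergodicity. For $m=2$ and $\beta=1$, $M$ is a four-sphere and $\Psi_0=3(\sin x-x\cos x)/x^3$ with $x=\pi(\xi_1-\xi_2)$.

**Theorem 1.** *Let $\Lambda=\{1,\dots,N\}$, $n=1$ and $\tau=N/(\pi\rho W)^2$. For both symmetry classes, every even $m$, every $E\in(-2,2)$ and every compact $\mathcal K\subset\mathbb R^m$,*
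$$\lim_{W\to\infty}\ \sup_{N\ge W}\ \sup_{\xi\in\mathcal K}|R(\xi)-\Psi_\tau(\xi)|=0 .$$

**Theorem 2.** *Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ with $d\ge2$ and $4\mid L$. Let $E=0$, and fix $n$, $\beta$ and an even $m$. The following limits are locally uniform in $\xi$.*

*(a) Suppose $W\to\infty$ and $L/W\to\infty$. If $d=2$, suppose also that $W^2/\log L\to\infty$. Then $R\to\Psi_0$.*

*(b) Let $d=2$ and let $n$ be even. If $W^2/\log L\to0$, then $R\to1$. If $W\to\infty$ and $L/W\to\infty$, then $R\to\Psi_0$ if and only if $W^2/\log L\to\infty$.*

The theorem of [1] is the case $m=2$, $\beta=1$, $W^2=N^{1+\theta}$ of Theorem 1. Theorem 1 covers all even moments and leaves no gap between the regimes. Theorem 2 locates the two-dimensional crossover at the conjectured scale. For $d\ge3$ it allows $W$ to grow arbitrarily slowly, with no upper bound on the volume.

Theorem 2 is proved only at the band centre, and its part (b) only for even $n$. No claim is made about eigenvectors.

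The dual representation and the transfer operator come from [1–6]. The new step in Theorem 1 is a bound for complex $\xi$ derived from Hölder's inequality. It reduces the problem to finitely many group representations at a time.

Theorem 2 follows the analogy with Heisenberg models stressed by Spencer [14]. It uses reflection positivity [15, 16] and Mermin's inequality [17]. Reflection positivity for non-positive weights appears in [18, 19]. Here the signs are controlled by a permanent inequality and by interpolation of Schatten norms.

Constants $c,C$ never depend on $N$ or $W$.

## 2. The dual model

The group $\Gamma=Sp(m)$ (for $\beta=1$) or $U(m)$ (for $\beta=2$) acts on $V$ by conjugation. Let $\operatorname{Det}X$ be the product of the $m$ eigenvalues of $X$. This is a polynomial, which we extend to $V\otimes\mathbb C$.

**Lemma 1.** *Let $X_a\in V$, indexed by the rows of $H$, be centred Gaussian with $\mathsf E(A\cdot X_a)(B\cdot X_b)=S_{ab}\,A\cdot B$. Then $F(z)=\mathsf E\prod_a\operatorname{Det}(z+iX_a)$.*

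*Proof.* Take Grassmann column vectors $\psi_a,\bar\psi_a$ of length $m$, and put $B_{ab}=\bar\psi_a^T\psi_b$.

For $\beta=2$ let $\Sigma_a=-\psi_a\bar\psi_a^T$. Then $\Sigma_a\cdot\Sigma_b=-B_{ab}B_{ba}$.

For $\beta=1$ let $\Omega=\begin{pmatrix}0&I\\-I&0\end{pmatrix}$. Realize $V\otimes\mathbb C$ as the complex $2m\times2m$ matrices $X$ with $\Omega X$ antisymmetric, so that $X\cdot Y=\frac12\operatorname{Tr}XY$. Let $\chi_a=(\bar\psi_a,\psi_a)$ and $\Sigma_a=-\chi_a\chi_a^T\Omega$. Then $\Omega\Sigma_a$ is antisymmetric and $\Sigma_a\cdot\Sigma_b=-\frac12(B_{ab}+B_{ba})^2$.

In both cases
$$\mathbb E\,e^{-\sum H_{ab}B_{ab}}=e^{-\frac12\sum S_{ab}\Sigma_a\cdot\Sigma_b}=\mathsf E\,e^{i\sum X_a\cdot\Sigma_a}.$$
Multiply by $e^{\sum z\cdot\Sigma_a}$ and take the Berezin integral. The left side gives $F(z)$. On the right, $\int e^{X\cdot\Sigma_a}=\operatorname{Det}X$, by the determinant or Pfaffian formula for Gaussian Berezin integrals. ∎

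The field $X$ is the same on all orbitals of a site, and has covariance $J/n$ on $\Lambda$. Shift contours by $X_x=Y_x+i(E/2+\eta/N)$. With $\bar Y=|\Lambda|^{-1}\sum_xY_x$, we get for $\eta\in\mathbb C^m$
$$\frac{F(E+\eta/N)}{Z(E)}=e^{\sum_a(E\eta_a/2+\eta_a^2/2N)}\,\Phi(\eta),\qquad \Phi(\eta)=\langle e^{-i\eta\cdot\bar Y}\rangle. \tag{1}$$
Here $\langle\cdot\rangle$ is normalized integration against the complex weight
$$\prod_xG(Y_x)^n\prod_{\text{edges }xy}e^{-nW^2|Y_x-Y_y|^2/2}. \tag{2}$$
In terms of the eigenvalues $y_a$ of $Y$,
$$G(Y)=\prod_ag(y_a),\qquad g(y)=c_E\,(E/2+iy)\,e^{-(y+iE/2)^2/2}.$$
The total weight is nonzero because $Z(E)>0$. By (1),
$$R(\rho\eta)=\Phi(\eta)\Big/\prod_a\Phi(\eta_aI)^{1/m}.$$
Since $\Psi_\tau(uI)=1$, it suffices to prove the convergence statements for $\Phi(\eta)$, with $\xi=\rho\eta$.

Put $r=\pi\rho$. Choose $c_E>0$ so that $|g(y)|^2=se^{1-s}$, where $s=y^2+E^2/4$. Then $g(-y)=\overline{g(y)}$ and $|g(\pm r)|=1$. Moreover
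$$g'(\pm r)=0,\qquad -(\log g)''(\pm r)=\kappa_\pm^2:=2r^2\pm irE,$$
where we take $\operatorname{Re}\kappa_\pm>0$.

Let $M_p=\{Q:Q^2=I,\ \operatorname{tr}Q=2p-m\}$ for $0\le p\le m$, so that $M=M_k$. The distance $\delta(Y)$ from $Y$ to $\bigcup_p rM_p$ satisfies $\delta^2=\sum_a(|y_a|-r)^2$. Hence
$$|G|\le e^{-c\delta^2}. \tag{3}$$

The normal space to $M_p$ at $Q$ consists of the matrices $A=A_+\oplus A_-$ commuting with $Q$. Its dimension is
$$D_p=m+\tfrac2\beta\,[p(p-1)+(m-p)(m-p-1)].$$
This has a strict minimum $D$ at $p=k$. If $X$ has normal component $A$, first-order perturbation theory gives
$$G(rQ+X)=\omega_p\,e^{-q(A)+O(|X|^3)},\qquad q(A)=\tfrac12\big(\kappa_+^2|A_+|^2+\kappa_-^2|A_-|^2\big), \tag{4}$$
where $|\omega_p|=1$ and $\omega_k=1$.

GOE and GUE correspond to one site with $n=N$. In that case (3), (4) and Laplace's method give $\Phi(\eta)\to\Psi_0(\rho\eta)$. This identifies $\Psi_0$ as their limit.

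## 3. Proof of Theorem 1

Put $h=1/W$, and consider any sequence with $h\to0$ and $Nh\ge1$. On $L^2(V)$ let
$$P=e^{h^2\Delta_V/2},\qquad K=GP .$$
These are contractions commuting with $\Gamma$. Errors in identities between functions are measured in $L^2$.

### 3.1 Times of order $W$

Let $\mathcal N_p=\{(Q,A)\}$ be the normal bundle of $M_p$. Give it the volume measure of $rM_p$ times $dA$, and let $\mathcal N=\bigsqcup_p\mathcal N_p$. The map $(Q,A)\mapsto rQ+A$ is a diffeomorphism from $\{|A|<r/2\}$ onto $\{\delta<r/2\}$, with Jacobian $\mathcal J=1+O(|A|)$. Define $\iota:L^2(\mathcal N)\to L^2(V)$ by
$$(\iota f)(rQ+\sqrt hA)=h^{-D_p/4}\mathcal J^{-1/2}f(Q,A)$$
on $\{\delta<r/2\}$, and by zero elsewhere. This is an equivariant partial isometry, and $\iota^*\iota\to1$ strongly.

Let $\omega$ be multiplication by $\omega_p$ on $\mathcal N_p$, and let $\mathbb 1$ be the indicator of $\mathcal N_k$. Let $\mathcal H=-\frac12\Delta_A+q(A)$ act on each fibre. The kernel of $e^{-t\mathcal H}$ is a product of Mehler kernels
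$$\Big(\frac{\kappa}{2\pi\sinh\kappa t}\Big)^{1/2}\exp\Big(-\frac{\kappa[(x^2+y^2)\cosh\kappa t-2xy]}{2\sinh\kappa t}\Big),\qquad\kappa=\kappa_\pm .$$
The ground energy on $\mathcal N_p$ has real part $\frac12D_p\operatorname{Re}\kappa_+$. On $\mathcal N_k$ it is real, and we call it $e_*$.

Consequently $T_t=e^{-t(\mathcal H-e_*)}$ converges in norm to a projection $T_\infty$ as $t\to\infty$. This projection vanishes on $\mathcal N_p$ for $p\ne k$. On each fibre of $\mathcal N_k$ it is $f\mapsto u_\infty\int u_\infty f\,dA$, where $u_\infty$ is a $\Gamma$-invariant Gaussian. On such a fibre we also have
$$\int T_t\mathbb 1\,dA=\Big|\frac{2\pi e^{\kappa_+t}}{\kappa_+\sinh\kappa_+t}\Big|^{D/2}. \tag{5}$$
This is bounded above and below for $1\le t\le\infty$.

**Lemma 2.** *Let $jh\to t<\infty$.*

*(a) For $f\in L^2(\mathcal N)$,*
$$K^j\iota f=\iota\,\omega^je^{-t\mathcal H}f+o(1),\qquad K^{*j}\iota f=\iota\,\bar\omega^je^{-t\mathcal H^*}f+o(1),\qquad P\iota f=\iota f+o(1).$$

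*(b) Let $t>0$, let $b$ be a linear function, and let the integers $s_l\ge0$ have fixed sum $s$. Then*
$$h^{-D/4}\,b^{s_1}K\cdots b^{s_j}K\,1=\iota\big(b(rQ)^se^{-t\mathcal H}\mathbb 1\big)+o(1).$$
*Moreover $\|(|G|P)^j1\|\le Ch^{D/4}$.*

*Proof.* Let $\mathsf B$ be Brownian motion in $V$ and put $Y_l=Y+\sqrt h\,\mathsf B_{lh}$. Then
$$K^j\varphi(Y)=\mathbb E\Big[\varphi(Y_j)\prod_{l=0}^{j-1}G(Y_l)\Big].$$
Take $Y=rQ+\sqrt hA$, with $(Q,A)$ and the Brownian path fixed. Let $\mathsf B^\perp$ be the normal component of $\mathsf B$ at $Q$. By (4),
$$\omega_p^{-j}\prod_{l<j} G(Y_l)\to\exp\Big(-\int_0^tq(A+\mathsf B^\perp_s)\,ds\Big).$$
The rescaled coordinates of $Y_j$ tend to $(Q,A+\mathsf B_t^\perp)$, and $b(Y_l)\to b(rQ)$. The Feynman–Kac formula therefore gives the asserted limits pointwise in $(Q,A)$, for bounded continuous $f$. It remains to dominate.

In (a) we may assume $f\in C_c(\mathcal N_p)$, by density. Gaussian tails give
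$$|K^j\iota f|\le Ch^{-D_p/4}e^{-c\operatorname{dist}(Y,rM_p)^2/h},$$
which suffices. The proofs for $K^*$ and $P$ are the same.

In (b), split according to whether $\max_l|Y_l-Y|\le\delta(Y)/2$. Use (3) on this event and Gaussian tails on its complement. This bounds both $|b^{s_1}K\cdots b^{s_j}K1|$ and $(|G|P)^j1$ by $Ce^{-c\delta(Y)^2/h}$. Dominated convergence applies near $rM$. After multiplication by $h^{-D/4}$, the other components have norm $O(h^{(D_p-D)/4})=o(1)$. ∎

Fix a finite set of irreducible representations of $\Gamma$ containing the trivial one. Let $\mathcal E\subset L^2(V)$, $\mathcal E'\subset L^2(\mathcal N)$ and $\mathcal P\subset L^2(M)$ be the sums of the corresponding isotypic components. The space $\mathcal P$ is finite dimensional and consists of smooth functions. It is preserved by $\mathcal A=\Delta_M/2r^2$.

**Lemma 3.** *If $jh\to t\in(0,\infty)$, then $e^{-t\mathcal H}$ is compact on $\mathcal E'$, and $K^j-\iota\,\omega^je^{-t\mathcal H}\iota^*\to0$ in operator norm on $\mathcal E$.*

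*Proof.* Derivatives along $\Gamma$ are bounded operators on $\mathcal E'$. Together with $\nabla_A$ they span the tangent spaces of $\mathcal N$. By Rellich's theorem, a bounded sequence $f$ in $\mathcal E'$ is therefore precompact if $|A|f$ is bounded in $L^2$ and $\nabla_Af$ is eventually bounded in $L^2$ on each compact set. With Mehler's formula this proves the first claim.

Let $f=f_h\in\mathcal E$ be unit vectors. The norms $\|K^lf\|$ decrease, so for some $l<j/2$ the vector $v=K^lf$ satisfies $\|v\|^2-\|Kv\|^2\le Ch$. Put $w=Pv$. Both $\|v\|^2-\|w\|^2$ and $\|w\|^2-\|Gw\|^2$ are at most $Ch$. Plancherel's theorem and (3) give
$$\|v-w\|^2+h^2\|\nabla w\|^2+\int\min(\delta^2,1)|w|^2\le Ch.$$
Thus $v=\iota\iota^*w+o(1)$, and $\iota^*w$ satisfies the compactness criterion.

By Lemma 2(a), along a subsequence $K^jf=\iota\varphi+o(1)$ with $\varphi$ fixed. Along a further subsequence, $\omega^je^{-t\mathcal H}\iota^*f$ converges to some $\varphi'$. Test against $\iota\zeta$ for fixed $\zeta$, and use the statement for $K^*$ in Lemma 2(a). This gives $\varphi=\varphi'$. Since the $f_h$ were arbitrary, the claim follows. ∎

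### 3.2 Arbitrary times

**Lemma 4.** *The operator $K$ has an eigenvalue $\lambda$ with $e^{-Ch}\le|\lambda|\le1$ and the following property. The powers $(K/\lambda)^j$ are bounded on $\mathcal E$, uniformly in $j$ and small $h$. If $jh\to t\in[0,\infty]$, $u\in L^2(\mathcal N_k)$ is invariant, and $\phi=\phi_h$ is bounded in $\mathcal P$, then*
$$(K/\lambda)^j\iota(\phi u)=\iota\big((e^{jh^2\mathcal A}\phi)\,T_tu\big)+o(1). \tag{6}$$

*Proof.* **Spectral decomposition.** Fix $t_0$ so large that $\|T_{t_0}-T_\infty\|$ is small. Put $\ell=\lfloor t_0/h\rfloor$ and $B=e^{\ell he_*}K^\ell$, acting on $\mathcal E$. By Lemma 3 and the strong convergence $\iota^*\iota\to1$,
$$(z-B)^{-1}=z^{-1}(1-\iota\iota^*)+\iota(z-\omega^\ell T_{t_0})^{-1}\iota^*+o(1). \tag{7}$$
This holds in norm, with uniform bounds, on $\{|z|\ge\frac12,\ |z-1|\ge\frac14\}$.

Let $\Pi$ be the Riesz projection of $B$ for the disc $|z-1|<\frac14$. It commutes with $K$ and $\Gamma$. Contour integration gives
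$$\Pi=\iota T_\infty\iota^*+o(1),\qquad \|B^\nu(1-\Pi)\|\le C2^{-\nu}.$$
Hence $\Pi$ has rank $\dim\mathcal P$, and rank one on invariant functions. So $\psi=\Pi\iota u_\infty=\iota u_\infty+o(1)$ satisfies $K\psi=\lambda\psi$ for some $\lambda$.

By Lemma 2(a), $\lambda^j\to e^{-te_*}$ whenever $jh\to t<\infty$. This gives the bounds on $|\lambda|$ and, with Lemma 2(a), proves (6) for finite $t$. It also gives
$$\|(K/\lambda)^j(1-\Pi)\|\le Ce^{-cjh}. \tag{8}$$

**Localization of $\psi$.** Fix $\epsilon>0$. By (3), $|\psi|\le(1-c_\epsilon)P|\psi|$ on $\{\delta>\epsilon/2\}$. Hence for $\sigma\ge\epsilon/2$,
$$\|1_{\delta>\sigma}\psi\|\le(1-c_\epsilon)\|1_{\delta>\sigma-\sqrt h}\psi\|+Ce^{-c/h}.$$
Iterating about $\epsilon/(2\sqrt h)$ times shows that $\|1_{\delta>\epsilon}\psi\|$ is smaller than any power of $h$. Since $\epsilon$ is arbitrary, the same holds for $\|1_{\delta>\epsilon}\nabla P\psi\|$.

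**The action of $K$ on the range of $\Pi$.** For $\phi\in\mathcal P$ put $\tilde\phi(rQ+A)=\chi(|A|)\phi(Q)$ near $rM$, and $\tilde\phi=0$ elsewhere. Here $\chi$ is smooth, equals $1$ near $0$, and is supported in $[0,r/2)$. Taylor expansion of $\tilde\phi$ under the Gaussian convolution gives
$$P(\tilde\phi\psi)=\big(\tilde\phi+\tfrac{h^2}2\Delta_V\tilde\phi\big)P\psi+h^2\nabla\tilde\phi\cdot\nabla P\psi+\tfrac{h^4}2\nabla^2\tilde\phi:\nabla^2P\psi+O(h^3).$$

The gradient of the invariant function $P\psi$ commutes with $Y$, and hence with $Q=\operatorname{sgn}Y$. It is therefore a normal direction. So the term $\nabla\tilde\phi\cdot\nabla P\psi$ vanishes off the support of $\chi'$, and it is negligible on that support by localization. The Hessian term is $o(h^2)$, because
$$\|h^2\nabla^2P\psi\|^2\le C(\|\psi\|^2-\|P\psi\|^2)\le C(1-|\lambda|^2)\le Ch .$$
Finally $\frac12\Delta_V\tilde\phi=\mathcal A\phi$ on $rM$, where $\psi$ concentrates. Multiplying by $G$, we obtain
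$$K(\tilde\phi\psi)=\lambda\big(\tilde\phi+h^2\widetilde{\mathcal A\phi}\big)\psi+o(h^2).$$

The map $U\phi=\Pi(\tilde\phi\psi)=\iota(\phi u_\infty)+o(1)$ is an equivariant isomorphism from $\mathcal P$ onto $\operatorname{Ran}\Pi$. Both $U$ and $U^{-1}$ are uniformly bounded, and
$$U^{-1}(K/\lambda)U=1+h^2\mathcal A+o(h^2).$$
By equivariance this operator fixes the constants exactly and preserves the mean-zero functions. On the latter, $\mathcal A\le-c$. Telescoping gives
$$\|U^{-1}(K/\lambda)^jU-e^{jh^2\mathcal A}\|\le j\,o(h^2)\,e^{-c(j-1)h^2}=o(1),$$
uniformly in $j$. With (8) this proves the uniform bound. It also proves (6) for $t=\infty$, because $T_\infty u$ is a constant multiple of $u_\infty$. ∎

### 3.3 Taylor coefficients

Fix $s\ge0$ and $b(Y)=\eta\cdot Y$. Use the representations occurring in $(V\otimes\mathbb C)^{\otimes s'}$ for $s'\le s$. Let $s_1,\dots,s_N\ge0$ be integers with sum $s$, and put $j=\lfloor1/4h\rfloor$. Up to a factor independent of the $s_x$, the integral of $\prod_xb(Y_x)^{s_x}$ against (2) is
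$$\mathcal I=\int v'\,P\,b^{s_{N-j}}K\cdots b^{s_{j+1}}K\,v\;dY, \tag{9}$$
where $v=b^{s_j}K\cdots b^{s_1}K1$ and $v'=b^{s_{N-j+1}}K\cdots b^{s_N}K1$. All the intermediate vectors lie in $\mathcal E$.

Pass to a subsequence on which $Nh\to t\in[1,\infty]$. Assume also that $h$ times each gap, between successive insertions or endpoints, converges in $[0,\infty]$. We evaluate (9) as follows.

- Apply Lemma 2(b) to $v$ and $v'$.
- Apply Lemma 4 to each of the at most $s+1$ stretches without insertions.
- At an insertion, use $b^{s_x}K\iota f=\iota(b(rQ)^{s_x}f)+o(1)$ for $f\in L^2(\mathcal N_k)$. This follows from Lemma 2(a), since $b^{s_x}G$ is bounded and continuous.

By the Markov property of $Q_t$ and the symmetry of the Mehler kernel,
$$h^{-D/2}\lambda^{-N}\mathcal I=\operatorname{vol}(rM)\Big(\int T_t\mathbb 1\,dA\Big)\,\mathbb E\prod_xb(rQ_{\tau x/N})^{s_x}+o(1).$$
Here we used that one step corresponds to Brownian time $\tau/N=h^2/r^2$, so the two end segments last only $O(h)$.

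For $s=0$, (5) shows that the total weight $\mathcal I_0$ satisfies
$$|\mathcal I_0|\ge c\,h^{D/2}|\lambda|^N. \tag{10}$$
The exponents $s_x$ were arbitrary. Hence, uniformly in the sites $x_1,\dots,x_s$,
$$\Big\langle\prod_ib(Y_{x_i})\Big\rangle-\mathbb E\prod_ib(rQ_{\tau x_i/N})\to0 .$$
Average over the sites. The resulting Riemann sum has mesh $h^2/r^2$ in Brownian time, so it differs from the integral by $O(h)$ in $L^2$. Therefore
$$\langle(\eta\cdot\bar Y)^s\rangle-\mathbb E\Big(r\int_0^1\eta\cdot Q_{\tau u}\,du\Big)^s\to0. \tag{11}$$

Thus every Taylor coefficient of $\Phi(\eta)-\Psi_\tau(\rho\eta)$ tends to zero. The functions $\Psi_\tau$ are locally bounded on $\mathbb C^m$, uniformly in $\tau$. By Cauchy's estimates, the next lemma completes the proof of Theorem 1.

### 3.4 A bound from Hölder's inequality

**Lemma 5.** *$\Phi$ is locally bounded on $\mathbb C^m$, uniformly for small $h$ and $N\ge1/h$.*

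*Proof.* **Scalar arguments.** For real $u$, the numerator of $\Phi(uI)$ is (9) with $s=0$ and with $K$ replaced by
$$K_\theta=e^{-i\theta\operatorname{tr}Y}K,\qquad\theta=u/N.$$
Only invariant functions occur, and all operator norms below refer to them. The end vectors have norm $O(h^{D/4})$ by Lemma 2(b). By (10),
$$0<\Phi(uI)\le C\|(K_\theta/\lambda)^{N-2j}\|\le e^{CNh}. \tag{12}$$

For complex $|\theta|\le h$, the operator $K_\theta$ is analytic in $\theta$ and $\|K_\theta-K\|\le C|\theta|$. So $B_\theta=(K_\theta/\lambda)^\ell$ satisfies $\|B_\theta-B\|\le C|\theta|/h+o(1)$.

By (7) there is $\sigma>0$ with the following property. For $|\theta|\le2\sigma h$, $B_\theta$ has one simple eigenvalue $\mu(\theta)$ in $|z-1|<\frac14$, and $\|B_\theta^\nu\|\le C|\mu(\theta)|^\nu$ for all $\nu$. The function $\mu$ is analytic and $\mu(0)=1$. Cauchy's estimates give, for real $|\theta|\le\sigma h$,
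$$\log|\mu(\theta)|\le\alpha\theta/h+C\theta^2/h^2,\qquad |\alpha|\le C,$$
with $\alpha$ real and independent of $\theta$.

Put $\varrho=\sigma Nh$. For $|u|\le\varrho$ use this estimate with $\nu=\lfloor(N-2j)/\ell\rfloor\le CNh$. For $|u|>\varrho$ use the last bound in (12). We get
$$\log\Phi(uI)\le C+\alpha'u\,1_{|u|\le\varrho}+C\varrho\log(1+u^2/\varrho^2),\qquad|\alpha'|\le C .$$

Let $\Theta(u)=\frac1m\log[Z(E+u/N)/Z(E)]$. By (1) and (12), $\Theta\le CN$ on $[-N,N]$. Since $Z$ is a polynomial of degree $mN$, Chebyshev's growth bound gives $\Theta(u)\le CN\log(e|u|/N)$ for $|u|>N$. Altogether, for all real $u$,
$$\Theta(u)\le C+\tfrac{\alpha'}m u\,1_{|u|\le\varrho}+\tfrac E2u\,1_{|u|\le N}+C\varrho\log\Big(1+\frac{u^2}{\varrho^2}\Big)+CN\log\Big(1+\frac{u^2}{N^2}\Big). \tag{13}$$

**General arguments.** Let $\mathsf p_z(u)=|\operatorname{Im}z|/(\pi|u-z|^2)$ be the Poisson kernel. For $z$ in a bounded set, the Poisson integral of the right side of (13) is uniformly bounded above. For the odd terms this follows from $\mathsf p_z(u)-\mathsf p_z(-u)=O(|u|^{-3})$ at infinity. For the logarithmic terms it follows, when $\operatorname{Im}z>0$, from
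$$\int \mathsf p_z(u)\,\varrho\log(1+u^2/\varrho^2)\,du=2\varrho\log|1-iz/\varrho|\le2|z|.$$
The lower half-plane is symmetric.

Since $m$ is even, Hölder's inequality gives, for real $u_1,\dots,u_m$,
$$\log|F(E+u/N)/Z(E)|\le\sum_a\Theta(u_a).$$
Every polynomial $f$ satisfies $\log|f(z)|\le\int\mathsf p_z\log|f|$ for nonreal $z$. Applying this in each variable gives
$$\log|F(E+\eta/N)/Z(E)|\le\sum_a\int\mathsf p_{\eta_a}\Theta\le C$$
for bounded $\eta$ with nonreal coordinates. Continuity and (1) finish the proof. ∎

## 4. Proof of Theorem 2

Now $E=0$ and $r=1$. The single-site weight
$$w=G^n=\operatorname{Det}(iY)^n\,e^{n(m-|Y|^2)/2}$$
is real. It changes sign when $n$ is odd. Let $\mathcal D(\mathbf p)=\sum_i(2-2\cos \mathbf p_i)$ on the dual torus, and put
$$\gamma=\frac1{W^2|\Lambda|}\sum_{\mathbf p\ne0}\frac1{\mathcal D(\mathbf p)}\asymp\begin{cases}W^{-2}\log L,&d=2,\\ W^{-2},&d\ge3.\end{cases}$$
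Below, $b(Y)=\eta\cdot Y$ with $\eta$ real and fixed.

### 4.1 Two inequalities from the matrix model

Let $\mathsf E$ be the Gaussian expectation with covariance $J/n$. For a function $\mathcal O$ of the field put
$$[\mathcal O]=\mathsf E\big(\mathcal O\,e^{\frac n2\sum_x|Y_x|^2}\big)=\text{const}\int\mathcal O\,e^{-\frac{nW^2}2\sum|\nabla Y|^2}dY .$$
Let $\mathcal Z=[\prod_x w(Y_x)]$, so that $\langle\mathcal O\rangle=[\mathcal O\prod_x w(Y_x)]/\mathcal Z$.

**Lemma 6.** *We have $\mathcal Z\ge1$ and*
$$\langle(\operatorname{tr}\bar Y)^2\rangle\le m/N+1/\operatorname{Tr}J. \tag{14}$$
*The right side tends to zero if $L/W\to\infty$.*

*Proof.* By Lemma 1 and Jensen's inequality,
$$\mathcal Z=e^{Nk}\,\mathbb E(\det H)^{2k}\ge\big(e^N\mathbb E|\det H|^2\big)^k.$$
Expand $\mathbb E|\det H|^2$ over pairs of permutations. A term vanishes unless every independent entry, counted together with its conjugate, occurs an even number of times. In that case the two permutations have the same fixed points, and the same cycles of length at least three up to orientation. They therefore have the same sign, so every term is nonnegative.

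The terms with equal permutations sum to at least $\operatorname{per}S$. The Egorychev–Falikman theorem [20] states that a doubly stochastic $N\times N$ matrix has permanent at least $N!/N^N\ge e^{-N}$. Since $S$ is doubly stochastic, $\mathcal Z\ge1$.

For (14) we average over a scalar shift, as in Wegner's estimate [21]. The diagonal entries of $H$ are i.i.d. Gaussian. Their mean $\sigma$ has variance $v\ge\operatorname{Tr}J/N^2$ and is independent of $H-\sigma I$. So $Z$ is the convolution of a nonnegative function with a Gaussian of variance $v$. It follows that $\log Z(u)+u^2/2v$ is convex. By (1) and the symmetry $Y\mapsto-Y$,
$$\langle(\operatorname{tr}\bar Y)^2\rangle=-\partial_u^2\log\Phi(uI)\big|_{u=0}=\frac mN-\frac{(\log Z)''(0)}{N^2}\le\frac mN+\frac1{N^2v}.$$
Finally $\operatorname{Tr}J=\sum_{\mathbf p}(1+W^2\mathcal D(\mathbf p))^{-1}\ge c(L/W)^d$. ∎

### 4.2 Chessboard estimates

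The Gaussian measure $\mathsf E$ is reflection positive across planes bisecting edges. We use the chessboard estimate [16, §4] in the following form. Tile $\Lambda$ by $\nu$ blocks, which are single sites or aligned dominoes. Since $4\mid L$, there is an even number of blocks in each direction. If $f_t$ is a real function of the field in block $t$, then
$$\Big|\Big[\prod_tf_t\Big]\Big|\le\prod_t\,[f_t^\sharp]^{1/\nu}. \tag{15}$$
Here $f^\sharp$ is the product of the reflected copies of $f$ over all blocks. No sign condition on $f_t$ is required. The unbounded functions used below are covered by truncation.

Choose $c_0>0$ with $|w|\le Ce^{-2c_0|Y|^2}$, and put $\|f\|_*=\sup|f|e^{-c_0|Y|^2}$. A *monomial* means a product of a bounded number of field coordinates at arbitrary sites.

**Lemma 7.**

*(i) For distinct sites, $|\langle\prod_if_i(Y_{x_i})\rangle|\le\prod_i\big(C\|f_i\|_*\big)$.*

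*(ii) For neighbours $x,y$ and any monomial $\mathcal O$, $|\langle(b(Y_x)-b(Y_y))\mathcal O\rangle|\le C/W$.*

*(iii) Let $W,L\to\infty$, and let $f$ be real and continuous with polynomial growth. Then $\limsup\langle f(Y_0)\rangle\le\max_{\bigcup_p M_p}f$.*

*(iv) For all $x,y$, $\langle(b(Y_x)-b(Y_y))^2\rangle\le C\gamma$.*

*Proof.* Include the factors $w$ in the block functions in (15), and divide by $\mathcal Z$. Blocks without an observable contribute $1$. Since $\mathcal Z\ge1$, a block with observable $f$ contributes at most $[\,|f^\sharp|\prod_x|w(Y_x)|\,]^{1/\nu}$.

We bound this using the Gaussian identity, valid for $\epsilon>0$ and $0\le\theta<1$,
$$\Big[e^{-\frac{n\epsilon}2\sum|Y_x|^2+\frac{n\theta W^2}2\sum|\nabla Y|^2}\Big]=\prod_{\mathbf p}\Big(\frac{1+W^2\mathcal D(\mathbf p)}{\epsilon+(1-\theta)W^2\mathcal D(\mathbf p)}\Big)^{\dim V/2}\le C_{\epsilon,\theta}^{|\Lambda|}. \tag{16}$$

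(i) Use single sites and $\theta=0$. Split complex $f_i$ into real and imaginary parts.

(ii) Use dominoes, one of which is $\{x,y\}$. Take $\theta=\frac12$ and use
$$|b(Y_x)-b(Y_y)|\le CW^{-1}e^{nW^2|Y_x-Y_y|^2/4}.$$

(iii) For $\theta=0$ and fixed $\epsilon$, the $|\Lambda|$-th root of the product in (16) tends to $1$. Apply the single-site bound to $1+sf$, take the limit, and then let $\epsilon\to0$. For $s>0$ this gives
$$1+s\limsup\langle f(Y_0)\rangle\le\sup|(1+sf)w|.$$
By (3), the right side is $1+s\max_{\bigcup M_p}f+o(s)$ as $s\downarrow0$.

(iv) This is the argument of [15]. Apply (15) to the functions $w(Y_x-\varphi_x)$, with $\varphi_x\in V$. A constant shift of the field leaves $[\,\cdot\,]$ unchanged, so $[\prod_xw(Y_x-\varphi_x)]\le\mathcal Z$. Equivalently,
$$\big\langle e^{-nW^2\sum\nabla Y\cdot\nabla\varphi}\big\rangle\le e^{\frac{nW^2}2\sum|\nabla\varphi|^2}.$$
Average over $\pm\varphi$ and expand to second order. This gives
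$$\Big\langle\Big(\sum\nabla Y\cdot\nabla\varphi\Big)^2\Big\rangle\le\frac1{nW^2}\sum|\nabla\varphi|^2.$$
Now take $\varphi=\eta\,(-\Delta)^{-1}(1_x-1_y)$. ∎

### 4.3 Proof of part (a)

Here $\gamma\to0$. For a signed measure, Lemma 7(iv) does not directly control higher correlations. The next lemma supplies this control. Fix a coordinate direction, and call the lattice hyperplanes orthogonal to it *layers*.

**Lemma 8.** *Fix $0<\epsilon<\frac14$. Let $x,y$ lie in one layer. Let $\mathcal O$ be a monomial involving neither that layer nor the next $l=\lfloor\epsilon L\rfloor$ layers. Then $\langle(b(Y_x)-b(Y_y))\mathcal O\rangle\to0$, uniformly in all the sites.*

*Proof.* Let $\mathsf P$ be the positive operator with kernel $e^{-nW^2|Y-Y'|^2/2}$, acting on square integrable functions of the field in one layer. Let $\mathsf w$ be the product of the factors of (2) within a layer. For a real polynomial $f$ of that field put
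$$\mathsf T_f=c\,\mathsf P^{1/2}f\mathsf w\,\mathsf P^{1/2},\qquad\mathsf T=\mathsf T_1.$$
These operators are self-adjoint and of trace class. Choose the normalization $c>0$ so that $\operatorname{Tr}\mathsf T^L=1$. If $f_i$ depends on layer $i$, then
$$\Big\langle\prod_if_i\Big\rangle=\operatorname{Tr}\,\mathsf T_{f_1}\cdots\mathsf T_{f_L}.$$

Write $\|\cdot\|_p$ for Schatten norms. Since $L$ is even, $\|\mathsf T\|_L=1$. Lemma 7(i) gives $\|\mathsf T_f\|_L^L=\operatorname{Tr}\mathsf T_f^L\le C^L$ for every monomial $f$. So $\|\mathsf T_f\|_L\le C$ for monomials, and by linearity also for $f=b(Y_x)-b(Y_y)$.

Take this last $f$, and let $f'$ be its translate to the next layer. By Lemma 7(ii) and (iv),
$$\|\mathsf T_f|\mathsf T|^{L/2-1}\|_2^2=\langle ff'\rangle=\langle f^2\rangle+O(1/W)\le C(\gamma+1/W).$$

Apply the three-lines theorem for Schatten classes [22, Ch. 2] to $z\mapsto\mathsf T_f|\mathsf T|^{z(L/2-1)}$. Use the exponent $L$ on $\operatorname{Re}z=0$ and the exponent $2$ on $\operatorname{Re}z=1$. At $z=l/(L/2-1)$ the interpolated exponent is $L/(l+1)$. Hence
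$$\|\mathsf T_f\mathsf T^l\|_{L/(l+1)}\le C(\gamma+1/W)^{l/(L-2)}\to0 .$$
The trace representing $\langle f\mathcal O\rangle$ has $L-l-1$ further factors. A bounded number of them have $\|\cdot\|_L\le C$, and the rest have $\|\cdot\|_L=1$. Hölder's inequality for traces finishes the proof. ∎

Fix $s$. Call $(x_1,\dots,x_s)$ *separated* if any two of its points have cyclic distance at least $2\epsilon L$ in the first coordinate and also in the second. For such a tuple we change $x_2$ to $x_1$ in $\langle\prod_ib(Y_{x_i})\rangle$ in three steps. Each step has error $o(1)$.

1. Keeping the first coordinate of $x_2$ fixed, change its other coordinates to those of $x_1+e_2$. This is Lemma 8 in direction $e_1$.
2. Move the point to $x_1+e_2$. This is Lemma 8 in direction $e_2$, which applies because $x_1$ lies in the preceding layer.
3. Move the point to $x_1$, using Lemma 7(ii).

Repeat for $x_3,\dots,x_s$. The tuples that are not separated form a fraction $O(\epsilon)$ of all tuples, and their correlations are bounded by Lemma 7(i). Average over the tuples and then let $\epsilon\to0$. We obtain
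$$\langle b(\bar Y)^s\rangle-\langle b(Y_0)^s\rangle\to0. \tag{17}$$

Choose bounded continuous invariant functions $\chi_p$ equal to $1$ on $M_p$ and to $0$ on the other $M_{p'}$. Pass to a subsequence on which $\langle\chi_p(Y_0)\rangle\to\pi_p$. Lemma 7(iii) gives $\pi_p\ge0$ and $\sum_p\pi_p=1$.

Let $f$ be a real polynomial, and let $f_p$ be its mean over $M_p$. Averaging $f$ over $\Gamma$ does not change $\langle f(Y_0)\rangle$. The averaged function agrees with $\sum_pf_p\chi_p$ on $\bigcup_pM_p$. Apply Lemma 7(iii) to their difference, with both signs. This gives
$$\langle f(Y_0)\rangle\to\sum_p\pi_pf_p. \tag{18}$$

Take $b=\operatorname{tr}$ and $s=2$. Then (14), (17) and (18) give $\sum_p\pi_p(2p-m)^2\le0$. So $\pi_k=1$, whatever the subsequence. By (17) and (18), all Taylor coefficients of $\Phi(\eta)$ converge to those of $\Psi_0(\rho\eta)$.

It remains to bound $\Phi$ for complex $\eta$ in a bounded set. Write
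$$e^{-i\eta\cdot\bar Y}=\prod_x(1+f(Y_x)),\qquad f(Y)=e^{-i\eta\cdot Y/|\Lambda|}-1.$$
Then $\|f\|_*\le C/|\Lambda|$. Expanding the product and using Lemma 7(i) gives $|\Phi(\eta)|\le(1+C/|\Lambda|)^{|\Lambda|}\le e^C$. Cauchy's estimates now prove (a). ∎

### 4.4 Proof of part (b)

For even $n$, $\langle\cdot\rangle$ is a probability measure. By Lemma 7(i), all moments of $Y_0$, and hence of $\bar Y$, are bounded uniformly in $W\ge1$ and $L$. We adapt Mermin's argument [17].

Let $\zeta$ be the antisymmetric operator on $V$ given by an element of the Lie algebra of $\Gamma$. For $\mathbf p\neq0$ put
$$\hat Y(\mathbf p)=\frac1{|\Lambda|}\sum_xe^{-i\mathbf px}Y_x,\qquad \mathcal L=\sum_xe^{i\mathbf px}\,\zeta Y_x\cdot\nabla_{Y_x},\qquad\mathcal S=\frac{nW^2}2\sum|\nabla Y|^2 .$$
The single-site weights are invariant, so integration by parts gives $\langle\mathcal L\mathcal O\rangle=\langle\mathcal O\,\mathcal L\mathcal S\rangle$. In particular,
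$$\langle|\mathcal L\mathcal S|^2\rangle=nW^2\sum_{\text{edges }xy}|e^{i\mathbf px}-e^{i\mathbf py}|^2\langle\zeta Y_x\cdot\zeta Y_y\rangle\le CW^2|\Lambda|\mathcal D(\mathbf p).$$

For $\mathcal O=\hat Y(\mathbf p)\cdot\zeta\bar Y$ we have $\mathcal L\mathcal O=|\zeta\bar Y|^2-|\zeta\hat Y(\mathbf p)|^2$. Apply the Cauchy–Schwarz inequality, and use the moment bounds and $W^2|\Lambda|\mathcal D(\mathbf p)\ge c$. This gives
$$\frac{\langle|\zeta\bar Y|^2\rangle^2}{W^2|\Lambda|\mathcal D(\mathbf p)}\le C\big\langle|\hat Y(\mathbf p)|^2(1+|\bar Y|^2)\big\rangle .$$

Sum over $\mathbf p\ne0$, using Parseval's identity, and then over a basis of the Lie algebra. Only scalar matrices are annihilated by every $\zeta$. So the traceless part $\bar Y^\circ$ of $\bar Y$ satisfies
$$\gamma\,\langle|\bar Y^\circ|^2\rangle^2\le C\big\langle|Y_0-\bar Y|^2(1+|\bar Y|^2)\big\rangle\le C\langle|Y_0-\bar Y|^2\rangle^{1/2}\le C. \tag{19}$$

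If $W^2/\log L\to0$, then $\gamma\to\infty$ and $L/W\to\infty$. By (14) and (19), $\langle|\bar Y|^2\rangle\to0$. Hence $\Phi\to1$ and $R\to1$.

Finally suppose that $W\to\infty$, $L/W\to\infty$ and $R\to\Psi_0$. By (14), $\Phi(uI)\to1$, so $\Phi(\eta)\to\Psi_0(\rho\eta)$ for real $\eta$. The law of $\bar Y$ is $\Gamma$-invariant, so $\Phi$ determines its characteristic function on all of $V$. Thus $\bar Y$ converges in law, and in moments, to the uniform distribution on $M$.

It follows that $\langle|\bar Y^\circ|^2\rangle\to m$ and $\langle|\bar Y|^2\rangle\to m$. By Lemma 7(iii), $\langle|Y_0|^2\rangle\to m$ as well. By translation invariance,
$$\langle|Y_0-\bar Y|^2\rangle=\langle|Y_0|^2\rangle-\langle|\bar Y|^2\rangle\to0.$$
Now (19) forces $\gamma\to0$, that is, $W^2/\log L\to\infty$. The converse is part (a). ∎
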